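# ANOMALOUS SCALING IN FLOWS WITH MEMORY

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

These notes prove that a passive scalar scales anomalously in a self-similar Gaussian flow whose eddies have a finite lifetime. No expansion is used: the lifetime is arbitrary, and so is the dimension $d\ge2$. The material is arranged as follows.

**Lecture 1.** Passive scalar with time-correlated velocities. Earlier results and main claims.

**Lecture 2.** Entropy of the scalar covariance. Dissipative anomaly and the second structure function.

**Lecture 3.** One scale magnified: the dissipation cannot be steady.

**Lecture 4.** Accumulation over scales and breakdown of normal scaling.

## LECTURE 1

In Kraichnan's model [2] the velocity is white in time and its spatial correlations are governed by an exponent $\xi$. The scalar correlators then obey closed equations. Their zero modes give the structure-function exponents [3]

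$$\zeta_{2n}=n(2-\xi)-\frac{2n(n-1)}{d+2}\,\xi+O(\xi^2).$$

Gawędzki [1] derived this anomaly from an inverse renormalization group, to low orders in $\xi$. He expected it to persist for velocities correlated in time, where the closed equations are lost. We shall prove this for the standard scale-invariant ensemble of such velocities.

Fix $d\ge2$, $0<\xi<1$ and $\tau>0$, and put

$$z=2-\xi,\qquad \ell_j=2^{-j/z}.$$

Let $\chi\ge0$ be smooth and supported in $(1,4)$, with $\sum_{j\in\mathbb Z}\chi(\ell_js)=1$ for $s>0$. On the unit torus, let $v=\sum_{j=0}^Nv_j$ be a sum of independent centered Gaussian shells with

$$\mathbb E\,v_j(t,x)\otimes v_j(s,y)=\sum_{q\in2\pi\mathbb Z^d\setminus0}\frac{\chi(\ell_j|q|)}{|q|^{d-2+2\xi}}\Big(I-\frac{q\otimes q}{|q|^2}\Big)e^{iq\cdot(x-y)-|q|^z|t-s|/\tau}.\tag{1}$$

Below the ultraviolet cutoff the spectrum of $v$ is a pure power. An eddy of size $\ell$ turns over in time $\ell^z$ and lives for a time $\tau\ell^z$, so $\tau$ is the Kubo number at every scale. The limit $\tau\to0$ corresponds to Kraichnan's model with exponent $\xi$, and $\tau\to\infty$ to a frozen flow.

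As in Lecture 4 of [1], the scalar obeys a damped equation:

$$\partial_tT+v\cdot\nabla T=\kappa\Delta T-\gamma T+\sum_ie_i\dot W_i .\tag{2}$$

Here $\gamma>0$ and $0<\kappa\le1$, and the $W_i$ are Brownian motions independent of each other and of $v$. The $e_i$ are pairs $c_q\cos q\cdot x$, $c_q\sin q\cdot x$ with $q\ne0$ and $0<\sum c_q^2|q|^2<\infty$.

The diffusive scale is $\eta=\kappa^{1/\xi}$. Let $M$ be the largest integer with $\ell_M\ge\eta$. We allow any $N\ge M$. For the stationary solution of (2) put

$$\bar\epsilon=\kappa\,\mathbb E|\nabla T|^2,\qquad S_p(r)=\sup_{|y|\le r}\mathbb E|T(t,y)-T(t,0)|^p .$$

Our main claims are collected in the following statement.

**Theorem.** *There is $\mu>0$, depending only on the ensemble (1), that is on $d,\xi,\tau,\chi$, with the following property. For every real $p\ge2$ and every $\delta>0$ there are $C,r_0>0$, independent of $\kappa$ and $N$, such that for $\eta\le r\le r_0$:*

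1. $C^{-1}\le\bar\epsilon\le C$;
2. $C^{-1}r^{2-\xi+\delta}\le S_2(r)\le C\,r^{2-\xi-\delta}$;
3. $S_p(r)\ge C^{-1}\,r^{\frac p2(2-\xi)-\mu(p-2)+\delta}$;
4. $\mathbb E|\nabla T|^p\big/(\mathbb E|\nabla T|^2)^{p/2}\ge C^{-1}\eta^{-\mu(p-2)}$.

In terms of inertial-range exponents,

$$\zeta_2=2-\xi,\qquad \zeta_p\le\tfrac p2\zeta_2-\mu(p-2)\quad\text{for all }p>2 .$$

Anomalous exponents for ensembles of this kind were computed perturbatively by Chertkov, Falkovich and Lebedev [4], by Antonov [5], and by Adzhemyan, Antonov and Honkonen [6]. They found that the exponents depend on $\tau$. The problem is therefore not governed by the Kraichnan fixed point; see [7] for the phase diagram.

Rigorous work has mostly concerned second moments. Anomalous dissipation and regularization are known for white velocities [8]. Luongo and Pappalettera [9] obtained them for Ornstein–Uhlenbeck velocities, under conditions on the decorrelation rates that make the corrections to the white model small. Fefferman and Mayboroda, and De Lellis [10], treated a model of swept eddies.

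The closest result on higher moments is due to Armstrong and Zahedi [11]. For the steady equation in a frozen flow whose stream matrix has a small Hurst exponent, they prove anomalous scaling and compute the exponents to leading order. That Hurst exponent corresponds to our $\xi$. We do not compute the exponents, but we need neither small $\xi$ nor small $\tau$. We know of no earlier proof of claims 3 and 4 for the ensemble (1).

Let us fix the notation. Constants in $\lesssim$ and $\asymp$ do not depend on $\kappa$, $N$ or scale indices. We write $\|\cdot\|$ for the spatial $L^2$ norm and $\|\cdot\|_p$ for the $L^p$ norm on the probability space. We fix a smooth probability density $\psi$ supported in the unit ball, and set $\psi_\rho=\rho^{-d}\psi(\cdot/\rho)$. Suprema of Gaussian fields are estimated by the Dudley and Borell–TIS inequalities.

Each shell is a finite sum $v_j=\sum_a\sigma_a(x)g_a(t)$. The $\sigma_a$ are divergence-free modes. The $g_a$ are independent Ornstein–Uhlenbeck processes of unit variance, with rates $\omega_a\asymp2^j$ and joint generator

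$$\mathcal L=\sum_a\omega_a(\partial_a^2-g_a\partial_a).$$

By Poisson summation, the equal-time covariance of $v_j$ is

$$(2^j\ell_j)^2\sum_{n\in\mathbb Z^d}R\big((x-y+n)/\ell_j\big),$$

where $R$ is Schwartz, isotropic and divergence-free. Since $1<z<2$,

$$\sum_{j\le m}2^j\ell_j\lesssim2^m\ell_m,\qquad \sum_{j>m}2^j\ell_j^2\lesssim2^m\ell_m^2=\ell_m^\xi .\tag{3}$$

To *magnify by $k$* means to measure lengths in units of $\ell_k$ and times in units of $2^{-k}$. The torus then has side $\ell_k^{-1}$. Shell $j$ becomes shell $j-k$ with the same spectral density, and the diffusivity becomes $\asymp\ell_{M-k}^\xi$.

Let $P_{t,s}$ be the propagator of the *free equation* $\partial_t\theta+v\cdot\nabla\theta=\kappa\Delta\theta$. Then

$$T(t)=\sum_i\int_{-\infty}^te^{-\gamma(t-s)}P_{t,s}e_i\,dW_i(s).\tag{4}$$

Given $v$, the variable $T(t,x)$ is Gaussian with bounded variance. Hence all its moments are bounded.

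Let $\mathcal F_t$ be generated by the velocity and the forcing up to time $t$. Let $X_t$, $t\in\mathbb R$, be the particle

$$dX=v(t,X)\,dt+\sqrt{2\kappa}\,dW ,$$

with $W$ an independent Brownian motion and $X_t$ uniformly distributed given the environment. Its displacements are measured in $\mathbb R^d$. Write $\mathbb E_{t,x}$ for the expectation given the environment and $X_t=x$, so that $P_{t,s}\varphi(x)=\mathbb E_{t,x}\varphi(X_s)$.

For a free solution $\theta$, the process $\theta(s,X_s)$ is a continuous martingale in reversed time. Its quadratic variation on an interval $I$ is

$$A[\theta;I]=\int_I2\kappa|\nabla\theta|^2(s,X_s)\,ds .$$

This is the fluctuation–dissipation relation of Drivas and Eyink [12]. We use the notation $A[\,\cdot\,;I]$ for other fields too.

The first lemma is a standard estimate of Kipnis–Varadhan type [13].

**Lemma 1.** *For deterministic step functions $\alpha_j(t)\in\mathbb R^d$ of compact support,*

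$$\mathbb E\exp\sum_j\int\alpha_j(t)\cdot v_j(t,X_t)\,dt\le\exp\Big(C\sum_j\ell_j^\xi\int|\alpha_j|^2dt\Big).$$

*Moreover, $\|X_t-X_0\|_p\lesssim\ell_k$ for all $p<\infty$, $k\le M$ and $|t|\lesssim2^{-k}$.*

*Proof.* The stationary process $(g_t,X_t)$ has generator $\mathcal L+v\cdot\nabla+\kappa\Delta$. The middle term is antisymmetric and the last one is nonpositive. At fixed $x$, the top of the spectrum of $\mathcal L+\sum c_ag_a$ is $\sum c_a^2/\omega_a$. The $L^2$ bound on the Feynman–Kac evolution gives the first assertion.

For the second, the shells $j\le k$ contribute $\lesssim2^{-k}\sum_{j\le k}2^j\ell_j\lesssim\ell_k$, by stationarity. The remaining shells and $W$ contribute sub-Gaussian terms with variance parameter $\lesssim2^{-k}\ell_k^\xi=\ell_k^2$. ∎

## LECTURE 2

We need a substitute for the closed two-point equation, in a form that can later be localized. Magnify by some $k\le M$, and write $M$ for $M-k$ until the end of Proposition 3.

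Let $u=\sum_{j\ge0}u_j$. Either $u_j=v_j$ for all $j$, or $u_j$ is obtained from $v_j$ by multiplying each $\sigma_a$ by $(1-e^{-2\omega_a})^{1/2}$. We keep the notation $\sigma_a$ for the modes. In both cases $u_j$ has an isotropic covariance profile $R_j$. These profiles are bounded in Schwartz space, and $\hat R_j\ge c\hat R$.

Let $b$ be a deterministic divergence-free field, smooth in space and continuous in time. Consider

$$\partial_t\theta+(u+b)\cdot\nabla\theta=\kappa\Delta\theta,\qquad0\le t\le1,\qquad\|\theta(0)\|\le1 .\tag{5}$$

The datum $\theta(0)$ may be correlated with $g(0)$. We require only that the pair $(\theta(0),g(0))$ be independent of the noise driving $g$ at positive times.

The next lemma uses the matrix de Bruijn identity (compare [14]) for the covariance of $\theta$ conditioned on the present velocity.

**Lemma 2.** *Let $H_a(g)$ be symmetric Hilbert–Schmidt operators, polynomial in $g$. For every $\lambda>0$,*

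$$\Big|\int_0^1\sum_a\mathbb E\langle\theta,(g_aH_a-\partial_aH_a)\theta\rangle dt\Big|^2\le\log\Big(1+\frac1\lambda\Big)\int_0^1\sum_a\frac{\mathbb E\big(\|H_a\theta\|^2+\lambda\|H_a\|_{\rm HS}^2\big)}{\omega_a}\,dt .$$

*Proof.* It suffices to treat Galerkin truncations of (5). They have the form $\dot\theta=(J+D)\theta$, with $J(t,g)$ antisymmetric and $D\le0$ symmetric. The matrix $\varrho(t,g)=\mathbb E[\theta\otimes\theta\mid g(t)=g]$ is nonnegative, has trace at most 1, and solves

$$\partial_t\varrho=\mathcal L\varrho+[J,\varrho]+D\varrho+\varrho D .$$

Take $\Phi(x)=(x+\lambda)\log(1+x/\lambda)-x\ge0$ and differentiate $\mathbb E\operatorname{tr}\Phi(\varrho)$. The commutator drops out. The terms with $D$ are nonpositive, because $\varrho\,\Phi'(\varrho)\ge0$. Integration by parts in $g$ gives

$$\int_0^1\sum_a\omega_a\,\mathbb E\sum_{m,n}\frac{|(\partial_a\varrho)_{mn}|^2}{\Lambda_{mn}}\,dt\le\mathbb E\operatorname{tr}\Phi(\varrho(0))\le\log(1+1/\lambda).$$

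Here matrix elements are taken in an eigenbasis of $\varrho$, and $\Lambda_{mn}$ is the logarithmic mean of $\varrho_m+\lambda$ and $\varrho_n+\lambda$.

Gaussian integration by parts also gives

$$\mathbb E\langle\theta,(g_aH_a-\partial_aH_a)\theta\rangle=\mathbb E\operatorname{tr}(H_a\,\partial_a\varrho).$$

The logarithmic mean is at most the arithmetic mean, so $\sum_{m,n}\Lambda_{mn}|(H_a)_{mn}|^2\le\operatorname{tr}((\varrho+\lambda)H_a^2)$. The Cauchy–Schwarz inequality completes the proof. ∎

Let $w$ be the periodization of $\exp(-\sqrt{1+|x|^2})$. Its derivatives are $\lesssim w$, and $w\lesssim e^{-|x|}$, where $|x|$ is the distance on the torus.

**Proposition 3.** *Suppose $|b(t,x)|\le B(1+|x|)^{1/2}$ with $B\ge1$. For $0<\sigma<z$ and $r\le1/4$,*

$$\int_0^1\mathbb E\sup_{|y|\le r}\int w(x)\,|\theta(t,x+y)-\theta(t,x)|^2dx\,dt\lesssim B^Cr^\sigma .$$

*Proof.* As in hypocoercivity arguments [15], we test the equation against an observable linear in the velocity. We do this one shell at a time.

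*The test kernel.* Let $\beta$ be a smooth radial probability density, supported in $1/10\le|y|\le1/4$ and positive for $1/8\le|y|\le1/5$. Put $\beta_m=\ell_m^{-d}\beta(\cdot/\ell_m)$ and

$$\mathcal S_m=\sup_{|y|\le\ell_m/4}\int w\,|\theta(\cdot+y)-\theta|^2,\qquad \bar{\mathcal S}_m=\iint w(x)\beta_m(x-y)|\theta(x)-\theta(y)|^2 .$$

Any $y$ with $|y|\le1/4$ is a sum of two vectors in the annulus $1/8\le|\cdot|\le1/5$, and the admissible first summands have measure bounded below. The triangle inequality therefore gives $\mathcal S_m\asymp\bar{\mathcal S}_m$.

Fix $0\le m\le M$. There is a smooth radial $\varphi$, supported in $|y|\le1/4$, such that

$$2\,(R_m(0)-R_m(y)):\nabla^2\varphi=\beta_0-\beta_1 .\tag{6}$$

Indeed, with $r=|y|$ the left side is $2r^{1-d}(r^{d-1}d_m(r)\varphi')'$, where $d_m(r)=\hat y\cdot(R_m(0)-R_m(y))\hat y>0$. The right side has integral zero and is supported in an annulus. One integration thus yields a $\varphi'$ supported in that annulus. All bounds on $\varphi$ are uniform in $m$.

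For a kernel $F$ and a divergence-free field $V$, write

$$Q_F=\iint F(x,y)\theta(x)\theta(y),\qquad\mathcal A_V=V(x)\cdot\nabla_x+V(y)\cdot\nabla_y .$$

Under (5), $\dot Q_F=Q_{F'}$ with $F'=(\mathcal A_{u+b}+\kappa\Delta_x+\kappa\Delta_y)F$. On each of the two marginals of $F$, this operator acts as $(u+b)\cdot\nabla+\kappa\Delta$.

Choose, with $a$ running over shell $m$,

$$F=w(x)\,\ell_m^{-d}\varphi\big((x-y)/\ell_m\big),\qquad G^a=2^{-m}\mathcal A_{\sigma_a}F,\qquad G=\sum_ag_aG^a .$$

*Sizes.* Say that a kernel has *size* $s$ if it vanishes for $|x-y|>\ell_m/4$, is $\lesssim s\ell_m^{-d}w(x)$, and has both marginals $\lesssim s\ell_mw$. Let $H$ be the operator defined by the symmetrization of such a kernel. Writing $\theta(y)=\theta(x)+(\theta(y)-\theta(x))$, we get

$$|\langle\theta,H\theta\rangle|\lesssim s(\mathcal S_m+\ell_m),\qquad\|H\theta\|^2\lesssim s^2(\mathcal S_m+\ell_m^2),\qquad\|H\|_{\rm HS}^2\lesssim s^2\ell_m^{-d}.\tag{7}$$

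For a family of kernels we use pointwise $\ell^2$ norms in $a$. The last two bounds then hold after summation over $a$.

Let $\vartheta>0$ be small. An extra factor $w^{-2\vartheta}$ in the size leaves the last two bounds unchanged. In the first bound it replaces $\mathcal S_m$ by $\mathcal S_m^{1-2\vartheta}$, by Hölder's inequality.

The marginals of $F$ have all derivatives $\lesssim w$. Hence the family $(G^a)$ has size 1, and each further derivative costs a factor $\ell_m^{-1}$. Put

$$\Theta=1+\sup_xw^\vartheta\Big(\frac1{2^m\ell_m}\sum_{0\le j\le m}|u_j|+2^{-m}|\nabla u_m|\Big).$$

By (3), $\|\Theta\|_p\lesssim\sqrt{1+m}$ for all $p$. The kernel $G$ has size $\Theta w^{-\vartheta}$.

*The balance equation.* Let $H_a$ be the operator associated with

- the kernel $(-\omega_a+\kappa\Delta_x+\kappa\Delta_y+\mathcal A_{u_0+\dots+u_m})G^a$, if $a$ is in shell $m$;
- the kernel $\mathcal A_{\sigma_a}G$, if $a$ is in a shell $j>m$.

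For the remaining $a$ put $H_a=0$. Then

$$\frac d{dt}\mathbb EQ_G=\sum_a\mathbb E\langle\theta,(g_aH_a-\partial_aH_a)\theta\rangle+\mathbb EQ_\Gamma+\mathbb EQ_{\mathcal A_bG},\qquad\Gamma=\sum_{a\in\text{shell }m}\mathcal A_{\sigma_a}G^a .\tag{8}$$

Since $\kappa\ell_m^{-2}\lesssim2^m$, the family $(H_a)$ has size $2^m\Theta w^{-\vartheta}$ in shell $m$. In shell $j>m$ it has size $2^j\ell_j\ell_m^{-1}\Theta w^{-\vartheta}$. By (3), the squares of these sizes, divided by the rates, sum to $\lesssim2^m\Theta^2w^{-2\vartheta}$. We apply Lemma 2 with $\lambda=\ell_m^{d+2}$.

The kernel $\mathcal A_bG$ has size $B\Theta\ell_m^{-1}w^{-2\vartheta}$, and $|Q_G|\lesssim\Theta$.

By (6),

$$\Gamma=2^mw(x)(\beta_m-\beta_{m+1})(x-y)+O(2^m\ell_m^{1-d}w).$$

The error collects the derivatives falling on $w$ and the periodic images of $R_m$. The marginals of $\Gamma$ are $O(2^m\ell_m^2w)$. Therefore

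$$Q_\Gamma=-2^{m-1}(\bar{\mathcal S}_m-\bar{\mathcal S}_{m+1})+O(2^m\ell_m\mathcal S_m+1).$$

Let $y_m=\int_0^1\mathbb E\bar{\mathcal S}_m\,dt$. Integrate (8) in time and remove $\Theta$ by Hölder's inequality, using $\mathcal S_m\lesssim1$. Since $2^m\ell_m\le\ell_m^{-1}$, we obtain

$$2^m(y_m-y_{m+1})\lesssim B(1+m)\Big(1+2^{m/2}y_m^{(1-3\vartheta)/2}+2^{m/z}y_m^{1-3\vartheta}\Big).\tag{9}$$

*Summation.* Put $s=1-\sigma/z$ and $Y=\sum_{m\le M}2^{(1-s)m}y_m$. Multiply (9) by $2^{-sm}$ and sum over $m\le M$.

Abel summation bounds the left side from below by $cY-2^My_{M+1}$. The energy inequality gives $2^My_{M+1}\lesssim2^M\ell_M^2/\kappa\lesssim1$.

On the right side use $y_m\le2^{-(1-s)m}Y$. If $\vartheta$ is small compared with $s$ and with $1-1/z$, all three series converge geometrically. Hence $Y\lesssim B(1+Y^{1-3\vartheta})$, and so $Y\lesssim B^C$.

This proves the assertion for $r\ge\ell_M/4$. For smaller $r$, the energy inequality bounds the left side by $Cr^2/\kappa\lesssim r^z$. ∎

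Return to the original units. By (4),

$$\mathbb E|T(y)-T(0)|^2=\sum_i\int_0^\infty e^{-2\gamma t}\,\mathbb E\|(P_{t,0}e_i)(\cdot+y)-P_{t,0}e_i\|^2dt .$$

Apply Proposition 3 with $k=0$, $u=v$ and $b=0$ on each unit time interval. This gives **the upper bound in claim 2**.

Next we prove **claim 1**. The energy balance gives $\bar\epsilon\le\frac12\sum\|e_i\|^2$. For the lower bound we play compactness against nearly orthogonal data, an idea also used in [9].

Let $e=\cos q\cdot x$ be a forced mode. Put $\theta=P_{t,0}e$ and $Z=\kappa\,\mathbb E\int_0^1\|\nabla\theta\|^2dt$. By (4), $\bar\epsilon\gtrsim Z$.

The function $e^{in\theta}$ solves the free equation with the source $n^2\kappa|\nabla\theta|^2e^{in\theta}$. Comparing it in $L^1$ with $h_n=P_{t,0}e^{ine}$ gives

$$\mathbb E\|h_n(t)\|^2\ge1-2n^2Z\qquad(t\le1).$$

Proposition 3 provides $\rho$, independent of $n$, with $\int_0^1\mathbb E\|h_n-\psi_\rho*h_n\|^2dt\le1/16$.

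The scalar products of the functions $e^{ine}$ are the Bessel values $J_0(n-n')$, which tend to zero as $|n-n'|\to\infty$. We can therefore fix at least $32\|\psi_\rho\|^2$ integers $n$ whose Gram matrix has norm at most 2. The operator $\psi_\rho*P_{t,0}$ has Hilbert–Schmidt norm at most $\|\psi_\rho\|$. So one of these integers satisfies $\int_0^1\mathbb E\|\psi_\rho*h_n\|^2dt\le1/16$.

For that $n$ we get $1-2n^2Z\le1/4$. Hence $\bar\epsilon\gtrsim1$.

## LECTURE 3

We now examine a single scale. Suppose a particle saw a steady dissipation rate. Then $e^{i\lambda\theta}$, transported by the flow, would decay at a steady exponential rate. But Proposition 3 makes this function spatially regular. With positive probability the flow then almost stops nearby, and a regular function cannot decay in a flow at rest. This lecture turns that contradiction into an estimate uniform in the scale.

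Magnify by $k$ throughout, and set $K=70$. We measure the velocity near a point by

$$V_j(t,x)=\sup_y\frac{|v_j(t,y)|}{2^j\ell_j}\Big(1+\frac{|y-x|}{\max(\ell_j,1)}\Big)^{-1/2},\qquad\Xi(t,x)=\sum_j2^{-(1-1/z)|j|}\,V_j(t,x).$$

Note that $\Xi(t,x)\le(1+|x-x'|)^{1/2}\,\Xi(t,x')$.

The memory of the flow can be separated off as a smooth drift. For a mode in a shell $j\ge0$ and for $t\ge1$, write

$$g_a(t)=\sqrt{1-e^{-2\omega_a}}\;g_a'(t)+\big[e^{-\omega_at}g_a(0)+e^{-\omega_a}n_a(t)\big].$$

Here $g_a'$ is stationary, and $g_a'(1)$ is the normalized innovation of $g_a$ over $[0,1]$. The process $n_a$ is an Ornstein–Uhlenbeck process started from zero at time 1. The two are driven by independent noises, obtained by splitting the noise of $g_a$ on an enlarged probability space.

Thus $v_j=u_j+b_j$, where $b_j$ collects the brackets, and

$$v=u+b,\qquad u=\sum_{j\ge0}u_j,\qquad b=\sum_{j<0}v_j+\sum_{j\ge0}b_j\qquad(t\ge1).\tag{10}$$

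The field $u$ is of the kind considered in Lecture 2. It is independent of $(\mathcal F_0,b)$.

The multiplier $e^{-t|q|^z/\tau}$ acts on shell $j$ as convolution with a Schwartz kernel of width $\ell_j$ and mass $\lesssim e^{-c2^jt}$. The rest of $b$ is Gaussian and independent of $\mathcal F_0$. Consequently, on the event $\Xi(0,x_0)\le L$, the quantity

$$\sup_{1\le t\le K+2}\ \sup_x\frac{|b(t,x)|}{(1+|x-x_0|)^{1/2}}\tag{11}$$

has conditional moments of all orders given $\mathcal F_0$, bounded in terms of $L$. The contribution of $b_j$ to these bounds is $O(e^{-c2^j})$.

For $t\in[1,2]$ and $\psi_x=\psi_\rho(x-\cdot)$, define the event that the flow is almost at rest near $x$:

$$\mathcal T_x=\big\{\|P_{K,t}^*\psi_x-\psi_x\|_{L^1}\le\tfrac1{16}\big\}.$$

**Lemma 4.** *Given $\rho\le1/4$, $L$ and $\varepsilon>0$, there are $p_0>0$ and $k_0$ with the following property. For $k_0\le k\le M-k_0$, on the event $\Xi(0,x)\le L$,*

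$$\mathbb P\big(\,\mathbb P(\mathcal T_x\mid\mathcal F_t)<p_0\ \big|\ \mathcal F_0\big)\le\varepsilon .$$

*Proof.* Take $x=0$ and write $\psi$ for $\psi_x$. For parameters $J\ge0$ and $\varepsilon'>0$, let $v_{\le J}=\sum_{j\le J}v_j$ and

$$\mathcal E=\Big\{\int_t^{t+K}\sup_{B_1}|v_{\le J}|\,ds\le\varepsilon'\Big\}.$$

*The fine shells do little.* Condition on $\mathcal F_0$, on the shells $j\le J$, and on $b_{>J}=\sum_{j>J}b_j$. The remaining velocity $\sum_{j>J}u_j$ is stationary. Denote its coordinates by $g$.

The function $m(s,g)=\mathbb E[P_{s,t}\psi\mid g(s)=g]$ solves $\partial_sm=\mathcal Lm-v\cdot\nabla m+\kappa\Delta m$. Its energy identity gives

$$\int\sum_a\omega_a\,\mathbb E\|\partial_am\|^2ds\le\tfrac12\|\psi\|^2 .$$

In the derivative of $\mathbb E\langle\psi,m\rangle$, the fine shells contribute $\sum_a\mathbb E\langle\sigma_a\cdot\nabla\psi,\partial_am\rangle$. By Cauchy–Schwarz and (3),

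$$\mathbb E\|P_{K,t}^*\psi-\psi\|^2\le2\|\psi\|^2-2\,\mathbb E\langle\psi,P_{K,t}\psi\rangle\le C_\rho\Big(\ell_J^{\xi/2}+\kappa+\int_t^K\sup_{B_1}|v_{\le J}+b_{>J}|\,ds\Big).\tag{12}$$

Both $\psi$ and $P^*_{K,t}\psi$ are probability densities. Their $L^1$ distance is therefore $2\int(\psi-P^*_{K,t}\psi)_+\lesssim\|P_{K,t}^*\psi-\psi\|$.

*The other shells can be stopped.* Let $\mathcal G$ be generated by $\mathcal F_t$ and all shells except shell 0. Write $v_{\le J}=Y+n$, where $n$ is the innovation of shell 0 after time $t$. Then $Y$ is $\mathcal G$-measurable and $n$ is independent of $\mathcal G$.

Let $\mathcal X$ be the closed span, in $L^1([t,t+K];C(\bar B_1))$, of transverse plane waves multiplied by functions of time. As $k\to\infty$, the law of $n$ converges weakly to a Gaussian law on $\mathcal X$.

This limit has full support. Indeed, the closure of its Cameron–Martin space contains arbitrary time profiles multiplied by transverse waves whose wave vectors lie in an open annulus. Analyticity in the wave vector extends this to all transverse waves.

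The bounds used for (11) also control the spatial $C^1$ norm and the temporal $C^{1/3}$ norm of $Y$ on $B_1$, with constants depending on $J$ and $L$. So, with conditional probability at least $1-\varepsilon/4$ given $\mathcal F_0$, the field $Y$ lies in a fixed compact subset of $\mathcal X$. Cover this set by finitely many balls of radius $\varepsilon'/2$. Full support and weak convergence then give $p_1>0$ such that $\mathbb P(\mathcal E\mid\mathcal G)\ge p_1$ whenever $Y$ is in that set and $k$ is large.

*Conclusion.* Put

$$\Psi=\frac{1_{\mathcal E}}{\max(p_1,\mathbb P(\mathcal E\mid\mathcal G))}.$$

This variable depends only on the shells $j\le J$. It satisfies

$$\Psi\le1/p_1,\qquad\mathbb E[\Psi\mid\mathcal F_t]\le1,\qquad\mathbb E[\Psi\mid\mathcal F_0]\ge1-\varepsilon/4 .$$

By (12), we have $\mathbb E[\Psi1_{\mathcal T_x^c}\mid\mathcal F_0]\le\varepsilon/4$ provided $J$ and $M-k$ are large and $\varepsilon'$ is small. These choices do not involve $p_1$, so they can be made first.

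The variable $\mathbb E[\Psi1_{\mathcal T_x}\mid\mathcal F_t]$ lies in $[0,1]$ and has conditional mean at least $1-\varepsilon/2$. It is therefore at least $1/2$ outside an event of conditional probability $\varepsilon$. Take $p_0=p_1/2$. ∎

**Proposition 5.** *There is $\varepsilon_0=\varepsilon_0(d)>0$ such that for every $L$ there are $D_0>0$ and $k_0$ with the following property.*

*Let $k_0\le k\le M-k_0$. Let $\theta$ be a free solution with $\mathcal F_0$-measurable datum at time 0, and put $A_i=A[\theta;[i,i+1]]$. Let $a\ge0$ depend on $\mathcal F_0$ and on $(X_s)_{s\le0}$, with $\mathbb Ea=1$. Suppose that*

$$\int_1^2\mathbb E[a\,1_{\mathcal B_t}]\,dt\le\varepsilon_0,\qquad\mathcal B_t=\{|X_t-X_0|>L\ \text{ or }\ \Xi(0,X_0)>L\}.\tag{13}$$

*Then $D:=\max_{0\le i\le K}\mathbb E|A_i-a|\ge D_0$.*

*Proof.* We may assume $D\le1/50$. We sort the trajectories by the size of $a$. For $\nu>0$ let $1_\nu$ be the indicator of $[\nu,2\nu]$, and put $\lambda=(10\nu)^{-1/2}$.

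Write $\langle\!\langle\cdot\rangle\!\rangle$ for the expectation, averaged over the torus and integrated against $2\,d\nu$. For $s,s'>0$,

$$\int1_\nu(s)\,2d\nu=s,\qquad\int|1_\nu(s)-1_\nu(s')|\,2d\nu\le3|s-s'|,\qquad\int1_\nu(s)\,\lambda^2\,2d\nu\le0.14 .$$

Define

$$h(t,x)=\mathbb E_{t,x}\big[1_\nu(a)\,e^{i\lambda\theta(0,X_0)}\big],\qquad t\ge0 .$$

This is a free solution with $\mathcal F_0$-measurable datum. It satisfies $|h|\le1$ and $\langle\!\langle|h(t)|\rangle\!\rangle\le1$.

*Step 1: $h$ survives until time 2.* For $t\in[1,2]$ consider

$$U=\operatorname{Re}\big\langle\!\big\langle1_\nu(a)\,1_\nu(A_2)\,e^{i\lambda(\theta(0,X_0)-\theta(t,X_t))}\big\rangle\!\big\rangle .$$

Given the environment and $X_t$, the past and the future of the particle are independent. Cauchy–Schwarz therefore gives $U^2\le\langle\!\langle|h(t)|^2\rangle\!\rangle\,\mathbb EA_2$.

On the other hand, replacing $1_\nu(a)$ by $1_\nu(A_2)$ changes $U$ by at most $3D$. The inequality $\cos x\ge1-x^2/2$ and the martingale property then give

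$$U\ge\mathbb EA_2-3D-0.07\,\mathbb E(A_0+A_1)\ge0.77 .$$

Hence

$$\langle\!\langle|h(t)|^2\rangle\!\rangle\ge\tfrac12 .\tag{14}$$

*Step 2: $h$ is small at time $K$.* Condition on the environment and on $(X_s)_{s\ge K}$. By the Dambis–Dubins–Schwarz theorem, $\theta(0,X_0)-\theta(K,X_K)$ is a Brownian motion evaluated at the stopping time $A=A_0+\dots+A_{K-1}$.

Compare it with the same motion at the time $KA_K$, which is fixed by the conditioning. The difference has conditional second moment equal to the conditional mean of $|A-KA_K|$. Where $1_\nu(A_K)=1$, we have $e^{-\lambda^2KA_K/2}\le e^{-K/20}<1/32$.

Replacing $1_\nu(a)$ by $1_\nu(A_K)$ in the definition of $h$, we obtain

$$|h(K,x)|\le\tfrac1{32}+r(x),\qquad\langle\!\langle r^2\rangle\!\rangle\lesssim D,\tag{15}$$

where

$$r(x)=\mathbb E_{K,x}|1_\nu(a)-1_\nu(A_K)|+\big(\mathbb E_{K,x}[1_\nu(A_K)\lambda^2|A-KA_K|]\big)^{1/2}.$$

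*Step 3: $h$ is regular at an intermediate time.* Fix a centre $x_0$ and split $h(0)=h^{\rm in}+h^{\rm out}$. Here $h^{\rm in}$ is the restriction of $h(0)$ to the points $x$ with $|x-x_0|\le L+2$ and $\Xi(0,x)\le L$.

On $B_2(x_0)$ we have

$$|P_{t,0}h^{\rm out}(x)|^2\le\mathbb E_{t,x}[1_\nu(a)1_{\mathcal B_t}].$$

If $h^{\rm in}\ne0$, then $\Xi(0,x_0)\le L(L+3)^{1/2}$. Condition on $\mathcal F_0$ and on the drift $b$ of (10). Apply Proposition 3 with $\sigma=1$, centred at $x_0$ and on the time interval $[1,2]$, to the real and imaginary parts of $P_{t,0}h^{\rm in}/\|h^{\rm in}\|$. By (11),

$$\int_1^2\mathbb E\Big[\int_{B_1(x_0)}|P_{t,0}h^{\rm in}-\psi_\rho*P_{t,0}h^{\rm in}|^2\,\Big|\,\mathcal F_0\Big]dt\le C(L)\,\rho\int_{B_{L+2}(x_0)}\mathbb E_{0,x}1_\nu(a)\,dx .$$

Put $h^\rho=\psi_\rho*h$. Averaging over $x_0$ and integrating in $\nu$, we find

$$\int_1^2\langle\!\langle|h-h^\rho|^2\rangle\!\rangle\,dt\le C(d)\,\varepsilon_0+C(L)\,\rho .$$

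Choose $\varepsilon_0\le10^{-3}$, and then $\rho=\rho(L)$, so that the right side is at most $1/300$. There is then a deterministic $t\in[1,2]$ with

$$\langle\!\langle|h(t)-h^\rho(t)|^2\rangle\!\rangle\le\tfrac1{100},\qquad\mathbb E[a1_{\mathcal B_t}]\le3\varepsilon_0 .$$

By (14), $\langle\!\langle|h^\rho(t)|^2\rangle\!\rangle\ge1/4$. Also $|h^\rho|\le1$ and $\langle\!\langle|h^\rho|\rangle\!\rangle\le1$. Hence the $\mathcal F_t$-measurable set $\Omega=\{x:|h^\rho(t,x)|\ge1/8\}$ satisfies

$$\langle\!\langle1_\Omega\rangle\!\rangle\ge\tfrac18 .$$

*Step 4: the flow stops.* Let $p_x=\mathbb P(\mathcal T_x\mid\mathcal F_t)$. We have

$$\int1_\Omega(x)\,2d\nu\le8\int\psi_x(x')\,\mathbb E_{t,x'}[a]\,dx' .$$

The trajectories in $\mathcal B_t$ contribute at most $24\varepsilon_0$ to the mean of the right side. The others contribute, at the point $x$, at most

$$C\rho^{-d}\int_{|y-x|\le L+1}1_{\{\Xi(0,y)\le L\}}\,\mathbb E_{0,y}[a]\,dy .$$

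This last quantity is $\mathcal F_0$-measurable, and it vanishes unless $\Xi(0,x)\le L(L+2)^{1/2}$. Lemma 4 therefore gives

$$\langle\!\langle1_\Omega1_{\{p_x<p_0\}}\rangle\!\rangle\le24\varepsilon_0+C\rho^{-d}(L+1)^d\varepsilon\le\tfrac1{16},$$

once $\varepsilon$ is small enough. It follows that $\langle\!\langle1_\Omega1_{\mathcal T_x}\rangle\!\rangle\ge p_0/16$.

If $x\in\Omega$ and $\mathcal T_x$ occurs, then $|h^\rho(K,x)|\ge1/16$. By (15) this forces $\psi_\rho*r(x)\ge1/32$. Hence $p_0\lesssim\langle\!\langle r^2\rangle\!\rangle\lesssim D$. ∎

## LECTURE 4

It remains to add up the fluctuations found at the separate scales. We use entropy increments, as in the method of local entropy averages [16]. We return to the original units.

First we remove the forcing over short times. For $t\ge0$ write

$$T(t)=e^{-\gamma t}T^\circ(t)+T^+(t),\qquad T^\circ(t)=P_{t,0}T(0).$$

For $k\le M$, $t\le(K+1)2^{-k}$ and $p\ge1$, we claim that

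$$\|A[T^+;[0,t]]\|_p\lesssim2^{-k}\ell_k^2 .\tag{16}$$

Given $v$ and $X$, this variable is the squared norm of a Gaussian vector. Its conditional moments are therefore controlled by its conditional mean, which is at most

$$\sum_i\int_0^tA[P_{\cdot,s}e_i;[s,t]]\,ds .$$

The Burkholder–Davis–Gundy (BDG) inequality bounds the $L^p$ norm of the integrand by $C\|e_i(X_t)-e_i(X_s)\|_{2p}^2$. Lemma 1 now gives (16).

Since $A^{1/2}$ is a seminorm, for every interval $I\subset[0,t]$ we have

$$\big|A[T;I]^{1/2}-A[T^\circ;I]^{1/2}\big|\le\gamma t\,A[T^\circ;I]^{1/2}+A[T^+;I]^{1/2}.\tag{17}$$

Now define the normalized dissipation along the trajectory and its entropy:

$$f_k=\frac{2^k}{2\bar\epsilon}\,A[T;[-2^{-k},0]],\qquad\mathbb Ef_k=1,\qquad\mathcal H_k=\mathbb Ef_k\log f_k\ge0 .$$

Let $f_k'$ be the same variable on the preceding time interval, so that $f_{k-1}=(f_k+f_k')/2$. Stationarity, the convexity of $x\log x$ and Cauchy–Schwarz give

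$$\mathcal H_k-\mathcal H_{k-1}\ge\mathbb E\,\frac{(f_k-f_k')^2}{4(f_k+f_k')}\ge\tfrac18\big(\mathbb E|f_k-f_k'|\big)^2 .\tag{18}$$

**Proposition 6.** *There is $c_*>0$, depending only on the ensemble (1), such that $\mathcal H_n\ge c_*n-C$ for all $n\le M$.*

*Proof.* We may suppose $\mathcal H_n\le n$, since otherwise there is nothing to prove. Put $\hat{\mathbb E}=\mathbb E[f_n\,\cdot\,]$. For any variable $Z$, the entropy inequality states that

$$\hat{\mathbb E}Z\le\mathcal H_n+\log\mathbb Ee^Z .\tag{19}$$

We use it to verify (13) on half of the scales.

*The local velocity.* Let $\Xi_k$ be the quantity $\Xi$ at magnification $k$. Let $\Xi_k^*$ be the same sum, centred at $X_0$, with each $V_j$ replaced by its supremum over $0\le t\le3\cdot2^{-k}$.

The supremum belonging to the original shell $j$ has mean $\lesssim\sqrt{1+|j-k|}$ and sub-Gaussian fluctuations of order one. It enters $\Xi_k^*$ with weight $2^{-(1-1/z)|j-k|}$. The shells are independent of each other and of $X_0$. Hence

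$$\log\mathbb E\exp\sum_{k=1}^n\Xi_k^*\lesssim n .$$

*The displacement.* Put

$$Y_k(t)=\ell_k^{-1}\Big|\sum_{j>k}\int_0^tv_j(s,X_s)\,ds+\sqrt{2\kappa}\,(W_t-W_0)\Big| .$$

For any times $t_k\in[0,3\cdot2^{-k}]$ we claim that $\log\mathbb E\exp\sum_{k=1}^nY_k(t_k)\lesssim n$.

To see this, bound the length of each vector by $\sqrt d$ times its largest signed coordinate. There are $(2d)^n$ choices of signed coordinate directions $\mathsf e_k$. For each choice, separate the velocity from $W$ by Cauchy–Schwarz, and apply Lemma 1 with

$$\alpha_j=2\sqrt d\sum_{k<j,\ k\le n}\ell_k^{-1}\,\mathsf e_k1_{[0,t_k]}.$$

Then $\ell_j^\xi\int|\alpha_j|^2dt\lesssim2^{-(2/z-1)(j-n)_+}$, and the sum over $j$ is $\lesssim n$. The Brownian term has variance $\lesssim\kappa\ell_n^{-\xi}\le1$. This proves the claim.

*Good scales.* By (19), for at least half of the indices $k\le n$,

$$\hat{\mathbb E}\,\Xi_k^*+\sup_{0\le t\le3\cdot2^{-k}}\hat{\mathbb E}\,Y_k(t)\le C_1,\tag{20}$$

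where $C_1$ depends only on the ensemble.

Let $\mathsf d(t)=|X_t-X_0|/\ell_k$, and let a bar denote the average over $[0,3\cdot2^{-k}]$. The definition of $\Xi^*_k$ gives

$$\mathsf d(t)\le Y_k(t)+C\,\Xi_k^*(1+\bar{\mathsf d})^{1/2},\qquad\Xi_k(t,X_t)\le\Xi_k^*(1+\mathsf d(t))^{1/2}.$$

Averaging the first inequality yields $\bar{\mathsf d}\lesssim1+\bar Y_k+(\Xi_k^*)^2$. By (20) and Markov's inequality, there is an $L$, depending only on the ensemble, such that

$$\hat{\mathbb P}\big(|X_{s+t}-X_s|>L\ell_k\ \text{ or }\ \Xi_k(s,X_s)>L\big)\le\varepsilon_0$$

for all $0\le s\le2^{-k}$ and $2^{-k}\le t\le2\cdot2^{-k}$.

The variable $f_k$ is an average of copies of $f_n$, shifted into the past by such times $s$. By stationarity, (13) therefore holds at magnification $k$ with $a=f_k$.

*The gain.* Apply Proposition 5 to $\theta=(2^k/2\bar\epsilon)^{1/2}T^\circ$. By (16), (17) and claim 1, each $A_i$ differs from the translate of $f_k$ by $i+1$ intervals by a term that tends to zero in $L^1$ as $k\to\infty$, uniformly in $\kappa$ and $N$.

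After enlarging $k_0$, the triangle inequality gives

$$\mathbb E|f_k-f_k'|\ge\frac{D_0}{2(K+1)}$$

for every $k$ that satisfies (20) and $k_0\le k\le n-k_0$. There are at least $n/2-2k_0$ such indices. All increments in (18) are nonnegative, so summing them proves the proposition. ∎

Put $\mu=c_*z/(2\log2)$. By Jensen's inequality under $\hat{\mathbb E}$, for $p\ge2$ and $n\le M$,

$$\mathbb Ef_n^{p/2}\ge e^{(p/2-1)\mathcal H_n}\gtrsim\ell_n^{-\mu(p-2)} .\tag{21}$$

The variable $f_M$ is a time average of $|\nabla T|^2/\mathbb E|\nabla T|^2$ along the trajectory. Its moments are thus at most those of this ratio, and (21) with $n=M$ proves **claim 4**.

Finally, we pass from dissipation to increments. Let $t=2^{-n}$ and $r=2^{\delta'n}\ell_n$, with $\delta'>0$ small and $n\le M$ large. By claim 1, (16), (17) and (21),

$$\mathbb E\,A[T^\circ;[0,t]]^{p/2}\gtrsim\ell_n^{\,pz/2-\mu(p-2)} .\tag{22}$$

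The martingale $T^\circ(s,X_s)$ ends at $T(0,X_0)$. Its starting value $T^\circ(t,X_t)$ is the conditional mean of $T(0,X_0)$ given the environment and $X_t$. The BDG inequality and conditional Jensen therefore give

$$\mathbb E\,A[T^\circ;[0,t]]^{p/2}\lesssim\mathbb E\big|T(0,X_0)-(\psi_r*T)(0,X_t)\big|^p .$$

On the event $|X_t-X_0|\le r$, the difference on the right is at most a constant times the average of $|T(0,X_0+y)-T(0,X_0)|$ over $|y|\le2r$. Since $X_0$ is independent of $T$, this event contributes $\lesssim S_p(2r)$.

By Lemma 1, the complementary event has probability smaller than any power of $2^{-n}$. As $T$ has bounded moments, it contributes $O(2^{-pn})$, which is negligible compared with (22).

The triangle inequality gives $S_p(2r)\lesssim2^{p\delta'n}S_p(\ell_n)$. Hence

$$S_p(\ell_n)\gtrsim\ell_n^{\,pz/2-\mu(p-2)+pz\delta'} .$$

The same triangle inequality extends this bound to all distances between $\eta$ and a fixed $r_0$. Taking $\delta'\le\delta/(pz)$ proves **claim 3** and, for $p=2$, **the lower bound in claim 2**. The theorem is proved. ∎

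**Summarizing.** In the scale-invariant Gaussian ensemble with $0<\xi<1$, at every Kubo number and in every dimension $d\ge2$, the second structure function scales normally and all higher ones scale anomalously. At each magnification the flow has a chance, bounded below, of almost stopping, and this prevents the dissipation along a trajectory from being steady. The resulting entropy grows linearly with the number of scales. It plays the part that the relevant composite fields play in the perturbative analysis of [1].

The argument gives no useful numerical value for $\mu$, and its constants are not uniform as $\tau\to0$ or $\tau\to\infty$. It uses $\xi<1$ through the first inequality in (3), which makes sweeping by larger eddies harmless. In this range the velocity becomes a distribution as $N\to\infty$. The range $\xi\ge1$, which contains the Kolmogorov value $4/3$, is not covered.
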